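\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\uA}{\underline{A}}
\newcommand{\uJ}{\underline{J}}
\newcommand{\uD}{\underline{D}}
\newcommand{\Pin}{\Psi^{\mathrm{in}}}
\newcommand{\bin}{b^{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

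\begin{document}

\title[Asymptotic completeness for charged scalar fields]
{Asymptotic Completeness in the Energy Space for Charged Scalar Fields with a Massive Photon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness in the energy space for scalar electrodynamics on $(3+1)$ dimensional Minkowski space, with scalar mass $1$ and photon mass $0<\mu<2$. Every solution of energy less than $16\pi/\mu$ scatters to free fields, and every free field is attained exactly once. Data of any prescribed energy are therefore covered when the photon mass is small. No weights, symmetry or additional regularity are assumed. The proof combines a nonlocal virial inequality, the rank one property of divergence free measures on small sets, and global null form estimates. It does not cover $\mu=0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of finite energy solutions to scalar electrodynamics with a massive photon, also called the Klein--Gordon--Maxwell--Proca system. The unknowns are a complex function $\phi$ and a real one-form $A=(A_0,\uA)$ on Minkowski space, whose metric is $g=(-1,1,1,1)$. With $D=\nabla+iA$ and $F=dA$, the equations are:
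\begin{equation}\label{system}
\nabla^\beta F_{\alpha\beta}+\mu^2A_\alpha=J_\alpha=\Im(\phi\overline{D_\alpha\phi}),
\qquad D^\alpha D_\alpha\phi=\phi .
\end{equation}
We assume throughout that $0<\mu<2$, so that a photon cannot decay into a charged pair. A small $\mu$ is the usual infrared regularization of electrodynamics. Dropping both mass terms gives the charge--scalar field equations studied by Lindblad and Sterbenz \cite{LS}.

The energy--momentum tensor of \eqref{system} is:
\begin{multline*}
T_{\alpha\beta}=F_{\alpha\gamma}F_\beta{}^\gamma+\mu^2A_\alpha A_\beta+\Re(D_\alpha\phi\overline{D_\beta\phi})\\
-\tfrac12g_{\alpha\beta}\big(\tfrac12F_{\gamma\delta}F^{\gamma\delta}+\mu^2A_\gamma A^\gamma+D^\gamma\phi\overline{D_\gamma\phi}+|\phi|^2\big).
\end{multline*}
It is divergence free, and for future directed causal vectors $X,Y$ it obeys the dominant energy condition in the form:
\begin{equation}\label{dec}
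T(X,Y)\geqslant-\tfrac12\,g(X,Y)\,|\phi|^2\geqslant0 .
\end{equation}
We write $\cE=\int T_{00}\,dx$ for the energy, and set $E_j=F_{0j}$ and $B=\curl\uA$.

The equations impose the Lorenz condition $\nabla^\alpha A_\alpha=0$, and finite energy only places $A$ in $L^2$. To pose the Cauchy problem we pass to a massive analog of the Coulomb gauge. Let $\Lambda_m=\sqrt{m^2-\Delta}$, let $\mathbb{P}$ be the projection onto divergence free fields, and define:
\begin{gather*}
\cR=\mathbb{P}+\mu\Lambda_\mu^{-1}(1-\mathbb{P}),\qquad \gamma=-\Lambda_\mu^{-2}\dv\uA,\\
\varphi=e^{i\gamma}\phi,\qquad \varpi=e^{i\gamma}D_t\phi,\qquad b=\cR\uA .
\end{gather*}
Then \eqref{system} is equivalent to the unconstrained system:
\begin{equation}\label{reduced}
\begin{gathered}
(\partial_t+ia_0)\varphi=\varpi,\qquad
(\partial_t+ia_0)\varpi=(\nabla_x+ia)^2\varphi-\varphi,\\
(\partial_t^2+\Lambda_\mu^2)b=\cR\,\Im\big(\varphi\overline{(\nabla_x+ia)\varphi}\big),
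\qquad a=\cR b,\qquad a_0=\Lambda_\mu^{-2}\Im(\varphi\overline\varpi),
\end{gathered}
\end{equation}
and the energy becomes:
\begin{equation}\label{energy}
2\cE=\|\varpi\|_2^2+\|(\nabla_x+ia)\varphi\|_2^2+\|\varphi\|_2^2+\|\partial_tb\|_2^2+\|\Lambda_\mu b\|_2^2+\|\Lambda_\mu a_0\|_2^2 .
\end{equation}
The finite energy states are thus exactly the elements $(\varphi,\varpi,b,\partial_tb)$ of:
\[
\cH=H^1\times L^2\times H^1\times L^2 .
\]
A \emph{free field} is a solution in $\cH$ of the linearization of \eqref{reduced} at zero, which is a pair of Klein--Gordon equations. Its energy $\cE_0$ is the quadratic part of $\cE$. A solution \emph{scatters} as $t\to\pm\infty$ if its difference from some free field tends to zero in $\cH$.

For scalar defocusing Klein--Gordon equations, the scattering of large solutions is classical. It goes back to Morawetz and Strauss \cite{MS}, and in the energy space to Brenner \cite{Br} and Ginibre and Velo \cite{GV}. Much less is known for minimally coupled fields in three space dimensions. When $\mu=0$, large solutions exist globally by the work of Eardley and Moncrief \cite{EM}, Klainerman and Machedon \cite{KM}, and Selberg and Tesfahun \cite{ST}, but these results do not describe the asymptotics. Lindblad and Sterbenz report that their paper began with the question of whether the finite energy method of \cite{KM} could be made to yield scattering.

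The decay theory that followed relies on weights and on higher derivatives. For a massless scalar, \cite{LS} treats small data and Yang and Yu \cite{YY} treat large data, while \cite{He,DMWY} construct solutions from localized radiation fields. For a massive scalar, the results of Psarelli \cite{Ps}, Klainerman, Wang and Yang \cite{KWY}, Fang, Wang and Yang \cite{FWY} and Chen \cite{Ch} also require the scalar field to be small. When all the fields are massive, the methods of Klainerman \cite{Kl} and Shatah \cite{Sh} handle small, smooth, decaying data. Schottdorf \cite{Sc} and Bejenaru and Herr \cite{BH} removed the decay assumption for small solutions of quadratic Klein--Gordon and Dirac--Klein--Gordon systems, under the non-resonance condition on the masses which we use here. A large data theory without weights exists for the energy critical Maxwell--Klein--Gordon equations in $(4+1)$ dimensions \cite{OT,KL}. We know of no such theorem for a minimally coupled relativistic system in $(3+1)$ dimensions.

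Here we prove one for \eqref{system}. There are two main difficulties, which we describe before stating the result.

The first is that the photon mass spoils the Morawetz estimates. It contributes the term $-\frac12\mu^2|\uA|^2$ to the spatial trace of $T$, a negative pressure which is known in plasma physics \cite{Ry}. We repair this with a nonlocal correction at the length scale $1/\mu$. The correction is tied to one Lorentz frame, and a concentration of energy need not stay at rest in any frame. To get around this we look at the solution from far away. A persistent concentration then becomes a one dimensional part of a divergence free tensor measure. By a theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}, such a part has rank one. It therefore carries no pressure in its own rest frame, and this contradicts the corrected virial inequality.

The second difficulty is time dilation. Locally in time, the energy norm is half a derivative above the scaling. But a beam of unit width and frequency $M$ stays together for a time $M$, and in global estimates this uses up the half derivative. In fact the $L^1(L^\infty)$ estimate for the electric potential loses a logarithm of $M$. We recover a power of $M$ from the cancellation between the electric and magnetic interactions of parallel beams. This is a massive form of the cancellation found by Machedon and Sterbenz \cite{MaS} and used globally by Krieger, Sterbenz and Tataru \cite{KST}.

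\begin{thm}[Asymptotic completeness]\label{main}
Let $0<\mu<2$.
\begin{enumerate}
\item[(a)] Every datum in $\cH$ has a global solution of \eqref{reduced} in $C(\R;\cH)$ with conserved energy. On bounded time intervals the solution depends continuously on the datum, and it is smooth if the datum is in $H^\infty$.
\item[(b)] For every free field there is exactly one such solution which scatters to it as $t\to+\infty$. The resulting wave operator $\Omega_+$ is a homeomorphism of $\cH$ onto an open subset of $\cH$, and $\cE\circ\Omega_+=\cE_0$. A solution scatters as $t\to+\infty$ if and only if:
\begin{equation}\label{criterion}
\liminf_{R\to\infty}\ \frac1R\int_0^R\|\phi(t)\|_{L^3}\,dt=0 .
\end{equation}
The corresponding statements hold as $t\to-\infty$.
\item[(c)] Every solution with:
\begin{equation}\label{threshold}
\mu\,\cE<16\pi
\end{equation}
scatters in both time directions. Hence $\Omega_\pm$ map the ball $\{\mu\cE_0<16\pi\}$ onto $\{\mu\cE<16\pi\}$, and the scattering operator $\Omega_+^{-1}\Omega_-$ is an energy preserving homeomorphism of that ball.
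\end{enumerate}
\end{thm}

\begin{rem}
With coupling constant $e$ and scalar mass $m$, condition \eqref{threshold} reads $e^2\mu\cE<16\pi m^2$. For small $\mu$ it allows arbitrarily strong fields and arbitrarily large charge. It is used only in Proposition \ref{virial}. We do not know whether any restriction on the energy is necessary.
\end{rem}

\begin{rem}
The theorem answers the question recorded in \cite{LS} for the massive system only. It does not settle the case $\mu=0$, even for a massive scalar. There the Coulomb force has long range, and the estimates of Sections \ref{sec_null}--\ref{sec_errII} are not uniform as $\mu\to0$.
\end{rem}

\subsection{Plan of the paper}
Section \ref{sec_prelim} fixes notation and recalls the function spaces. Section \ref{sec_virial} proves the virial inequality, and Section \ref{sec_mean} deduces that \eqref{threshold} implies \eqref{criterion}. Section \ref{sec_null} contains the null form estimates. In Section \ref{sec_errI} we state the bounds for the nonlinear terms and derive Theorem \ref{main} from them. These bounds are proved in Section \ref{sec_errII}. An appendix contains the linear estimates.

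\section{Some Preliminaries}\label{sec_prelim}

Implicit constants may depend on $\mu$. From now on $\nabla$ without an index is the spatial gradient, and $L^pL^q$ means $L^p_t(L^q_x)$. Frequencies are dyadic numbers $N\geqslant1$, and $f_N=P_Nf$ is the inhomogeneous Littlewood--Paley decomposition. A bound containing $N^{0+}$ holds with $N^\epsilon$ for every $\epsilon>0$.

\subsection{The reduced equations}
The operator $\cR$ has a smooth symbol, that of $\cR^2$ is $I-\xi\otimes\xi/(\mu^2+|\xi|^2)$, and $\dv\cR$ has order zero. In space-time components, the first equation of \eqref{system} gives:
\begin{equation}\label{EB}
\begin{aligned}
\partial_t\uA&=E+\nabla A_0,&\qquad \partial_tE&=-\curl B-\mu^2\uA+\uJ,\\
\partial_tA_0&=\dv\uA,& \dv E&=J_0-\mu^2A_0 .
\end{aligned}
\end{equation}
It follows that $A-d\gamma=(a_0,a)$ and $(\partial_t^2+\Lambda_\mu^2)\uA=\uJ$, which is \eqref{reduced}. Conversely, given a smooth solution of \eqref{reduced}, put $\uA=\cR^{-1}b$, $A_0=a_0+\partial_t\gamma$ and $\phi=e^{-i\gamma}\varphi$. The scalar equation gives $\partial_tJ_0=\dv\uJ$, and \eqref{EB} follows. Plancherel's theorem gives:
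\[
\|B\|_2^2+\mu^2\|\uA\|_2^2=\|\Lambda_\mu b\|_2^2,\qquad
\|E\|_2^2+\mu^2\|A_0\|_2^2=\|\partial_tb\|_2^2+\|\Lambda_\mu a_0\|_2^2 ,
\]
which proves \eqref{energy}. It also shows that $T$ is a continuous map from $\cH$ to $L^1$. By Kato's inequality $\|\varphi\|_3\lesssim\cE^{1/2}$, and $\|a\varphi\|_2\leqslant\|a\|_6\|\varphi\|_3$. Thus the energy controls the $\cH$ norm.

A \emph{half-wave} of sign $\sigma=\pm$ is a function which we measure relative to the flow $e^{-ith}$, where $h=\sigma\Lambda_1$ for scalars and $h=\sigma\Lambda_\mu$ for vectors. Complex conjugation reverses the sign. We set:
\[
u^\pm=\tfrac12(\varphi\pm i\Lambda_1^{-1}\varpi),\qquad b^\pm=\tfrac12(b\pm i\Lambda_\mu^{-1}\partial_tb),\qquad \Psi=(u^+,u^-,b^+,b^-).
\]
The $H^1$ norm of $\Psi$ is equivalent to the $\cH$ norm. The relation $b^-=\overline{b^+}$ is preserved by the iteration below. For scalar half-waves $f,f'$ of signs $\sigma,\sigma'$ define:
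\[
j_0(f,f')=\tfrac12\big(\sigma\Lambda_1f\,\overline{f'}+\sigma'f\,\overline{\Lambda_1f'}\big),\qquad
j(f,f')=\tfrac i2\big(\nabla f\,\overline{f'}-f\,\nabla\overline{f'}\big).
\]
When an argument is the pair $u=(u^+,u^-)$ we sum over its signs. Then $a_0=\Lambda_\mu^{-2}j_0(u,u)$, and \eqref{reduced} reads:
\begin{align}
(i\partial_t-\sigma\Lambda_\mu)b^\sigma&=-\tfrac\sigma2\Lambda_\mu^{-1}\cR\big(j(u,u)-a|\varphi|^2\big),\label{beq}\\
\int(i\partial_t-\sigma\Lambda_1)u^\sigma\,\overline{\Lambda_1\psi}\,dx
&=\sigma\int\big(a_0\,j_0(u,\psi)-a\cdot j(u,\psi)+\tfrac12|a|^2\varphi\overline\psi\big)\,dx ,\label{ueq}
\end{align}
where the test function $\psi$ is given the sign $\sigma$.

\subsection{Function spaces and linear estimates}
We use the Koch--Tataru spaces $U^2$ and $V^2$ over $L^2(\R^3)$, adapted to the flow of each half-wave. An atom of $U^2$ is a function $\sum_k1_{I_k}(t)e^{-ith}f_k$, with disjoint intervals $I_k$ and $\sum\|f_k\|_2^2\leqslant1$. The $V^2$ norm of $f$ controls the supremum and the quadratic variation of $e^{ith}f$. Let $Q_{<d}$ be the smooth cutoff to modulations $|\tau+h(\xi)|\leqslant d$, and let $Q_{\geqslant d}=1-Q_{<d}$. We need the following standard facts, for which see \cite{HHK}.

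First, $U^2\subset V^2\subset L^\infty L^2$, and $e^{ith}f$ has limits as $t\to\pm\infty$ if $f\in V^2$. The operators $Q_{<d}$ and the sharp cutoffs to time intervals are uniformly bounded on both spaces, and:
\begin{equation}\label{mod}
\|Q_{\geqslant d}f\|_{L^2L^2}\lesssim d^{-1/2}\|f\|_{V^2}.
\end{equation}
Second, the $U^2$ norm of the Duhamel integral of $G\in L^1_{loc}L^2$ is bounded by a constant times the supremum of $|\iint G\overline\psi|$, taken over $\psi$ with compact support in time and $\|\psi\|_{V^2}\leqslant1$. Third, linear and bilinear $L^2_t$ estimates for free waves extend to $U^2$, while linear $L^p_t$ estimates with $p>2$ extend to $V^2$. In particular, the Strichartz estimates give:
\begin{equation}\label{lowstr}
\|f_N\|_{L^pL^p}\leqslant C_N\|f_N\|_{V^2},\qquad \tfrac{10}3\leqslant p\leqslant\infty .
\end{equation}

\begin{lem}[Linear and bilinear estimates]\label{linear}
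One has:
\begin{equation}\label{disp}
\|P_Ne^{-ith}\|_{L^1\to L^\infty}\leqslant C_N(1+|t|)^{-3/2}.
\end{equation}
Let $1\leqslant\nu\lesssim N$. If the symbols $m_k$ satisfy $\sum|m_k|^2\lesssim1$, and each is supported in a cube of side $O(\nu)$, then $\sum\|m_kf\|_{U^2}^2\lesssim\|f\|_{U^2}^2$ and:
\begin{equation}\label{str}
\Big(\sum_k\|m_kf_N\|^2_{L^2L^\infty}\Big)^{1/2}\lesssim(N\nu)^{1/2}N^{0+}\|f_N\|_{U^2}.
\end{equation}
If $f,f'$ have Fourier supports in cubes of side $O(\nu)$, on which $e\cdot(\nabla h(\xi)-\nabla h'(\xi'))\geqslant\delta$ for some unit vector $e$, then:
\begin{equation}\label{bil}
\|ff'\|_{L^2L^2}\lesssim\nu\,\delta^{-1/2}\|f\|_{U^2}\|f'\|_{U^2}.
\end{equation}
\end{lem}

Estimate \eqref{str} is a Klein--Gordon form of the improved Strichartz inequality of Klainerman and Tataru \cite{KT}. The proofs are recalled in the appendix.

Suppose that $f,f'$ have frequencies $N_1\leqslant M$ and unit $U^2$ norms. Then:
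\begin{equation}\label{prod}
\begin{gathered}
\|P_\nu(ff')\|_{L^1L^\infty}\lesssim\nu N_1M^{0+},\qquad
\|P_\nu(ff')\|_{L^2L^2}\lesssim N_1(\nu/M)^{1/2}M^{0+},\\
\|Q_{\geqslant d}f\cdot f'\|_{L^1L^2}+\|f\cdot Q_{\geqslant d}f'\|_{L^1L^2}\lesssim d^{-1/2}M^{1+}.
\end{gathered}
\end{equation}
The last bound, and the first two when $\nu\sim M$, are immediate from \eqref{mod} and \eqref{str}. When $\nu\ll M$ we have $N_1\sim M$. In that case decompose both factors into cubes of side $\nu$, note that each cube interacts with $O(1)$ others, and apply Cauchy--Schwarz and \eqref{str}.

\section{A Space-time Estimate for the Energy--Momentum Tensor}\label{sec_virial}

In this section and the next we consider a global solution as in Theorem \ref{main}(a), whose proof is independent of them. By approximation with smooth solutions, $T$ is divergence free in the sense of distributions and obeys the usual local energy inequalities.

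\begin{prop}[Virial inequality in an arbitrary frame]\label{virial}
Assume \eqref{threshold}. Let $n$ be a future directed unit timelike vector, let $\chi\in C_c^\infty(\R^4)$ with $0\leqslant\chi\leqslant1$, and put $\chi_R=\chi(\cdot/R)$. Then for $R\geqslant1$:
\begin{equation}\label{virial_est}
\iint\chi_R^2\big(\tr T+T(n,n)\big)\,dxdt\ \geqslant\ c\iint|\chi_R\phi|^{10/3}\,dxdt-C ,
\end{equation}
where $c=c(\mu,\cE)>0$ and $C=C(\mu,\cE,n,\chi)$.
\end{prop}

\begin{proof}[Proof of estimate \eqref{virial_est}]
We may assume that the solution is smooth. The flux of $T(\partial_t,\cdot)$ through a hyperplane normal to $n$ is at most $\cE$. By \eqref{dec}, on each such hyperplane:
\begin{equation}\label{flux}
\int|\phi|^2\leqslant2\cE,\qquad\int T(n,n)\leqslant C_n\cE .
\end{equation}
We now change frame so that $n=\partial_t$, while $\cE$ continues to denote the original energy. Then:
\begin{equation}\label{trace}
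\tr T+T(n,n)=|\uD\phi|^2-\tfrac34\Box|\phi|^2+\tfrac12\big(|E|^2+|B|^2+3\mu^2A_0^2-\mu^2|\uA|^2\big),
\end{equation}
where $\uD$ is the spatial part of $D$. The second term contributes $O(R^{-1})$ to \eqref{virial_est}.

To treat the third term, replace $A$, $E$ and $\uJ$ by their products with $\chi_R$, and $B$ by the curl of the new $\uA$. By \eqref{flux}, this introduces errors of size $O(R^{-1})$ in the identities below. Their integrals over the time support of $\chi_R$ are $O(1)$, and we omit them. Let $m=\mu^2\Lambda_\mu^{-2}$, and with $L^2_x$ norms and inner products define:
\begin{gather*}
\Pi=\|E\|^2+\|B\|^2+3\mu^2\|A_0\|^2-\mu^2\|\uA\|^2,\\
I_1=\langle m\uA,E\rangle,\qquad I_2=\langle m\dv\uA,A_0\rangle,\qquad Y=\|m^{1/2}\nabla\uA\| .
\end{gather*}
From \eqref{EB} we compute:
\begin{align*}
\dot I_1&=\langle m(E+\nabla A_0),E\rangle-\langle mB,B\rangle-\mu^2\langle m\uA,\uA\rangle+\langle m\uA,\uJ\rangle,\\
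\dot I_2&=\langle m\dv\uA,\dv\uA\rangle-\langle m(E+\nabla A_0),\nabla A_0\rangle .
\end{align*}
Since $\mu^2(1-m)=m|\xi|^2$, we also have:
\[
\mu^2\|\uA\|^2-\mu^2\langle m\uA,\uA\rangle=Y^2=\langle mB,B\rangle+\langle m\dv\uA,\dv\uA\rangle .
\]
Combining these lines gives:
\begin{equation}\label{vir_id}
\Pi-\dot I_1+2\dot I_2=\|B\|^2+\langle m\dv\uA,\dv\uA\rangle+q-\langle m\uA,\uJ\rangle ,
\end{equation}
where:
\[
q=\|E\|^2+3\mu^2\|A_0\|^2-\langle m(E+\nabla A_0),E+2\nabla A_0\rangle .
\]
Put $x=(1-m)^{1/2}|\widehat E|$ and $y=\mu|\widehat{A_0}|$. On the Fourier side the integrand of $q$ is at least $x^2-3m^{1/2}xy+(1+2m)y^2$. This is non-negative because $9m\leqslant4+8m$. The first two terms on the right of \eqref{vir_id} add up to at least $Y^2$. For the last term, Cauchy--Schwarz gives:
\[
\|m\uA\|_\infty^2\leqslant\frac{Y^2}{(2\pi)^3}\int\frac{m(\xi)}{|\xi|^2}\,d\xi=\frac{\mu}{4\pi}Y^2 .
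\]
Using \eqref{flux}, we conclude that:
\[
|\langle m\uA,\uJ\rangle|\leqslant\Big(\frac{\mu\cE}{2\pi}\Big)^{1/2}Y\|\chi_R\uD\phi\|\leqslant Y^2+\frac{\mu\cE}{8\pi}\|\chi_R\uD\phi\|^2 .
\]
Now integrate \eqref{vir_id} in time, and recall that \eqref{trace} contains $\frac12\Pi$. The left side of \eqref{virial_est} is at least:
\[
\Big(1-\frac{\mu\cE}{16\pi}\Big)\iint\chi_R^2|\uD\phi|^2\,dxdt-C .
\]
To finish, apply Kato's inequality, \eqref{flux}, and $\|f\|_{10/3}^{10/3}\lesssim\|f\|_2^{4/3}\|\nabla f\|_2^2$ with $f=\chi_R|\phi|$.
\end{proof}

\section{Decay in the Mean for the Scalar Field}\label{sec_mean}

We use the following case of \cite[Theorem 1.3]{ADHR}. In the notation of that paper $\mathcal{A}=\dv$ and $\ell=2$, and the cone $\Lambda^2_{\mathcal A}$ consists of the matrices of rank at most one.

\begin{thm}[\cite{ADHR}]\label{rank}
Let $\bT$ be a matrix valued Radon measure on $\R^4$ with $\partial_\beta\bT^{\alpha\beta}=0$. Let $K$ be a Borel set whose two dimensional Hausdorff measure is zero. Then $d\bT/d|\bT|$ has rank one at $|\bT|$-almost every point of $K$.
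\end{thm}

\begin{prop}[Decay in the mean]\label{mean}
If \eqref{threshold} holds, then $R^{-1}\int_0^R\|\phi(t)\|_3\,dt\to0$ as $R\to\infty$.
\end{prop}

\begin{proof}
By Kato's inequality, $|\phi|$ is bounded in $H^1$ and Lipschitz in time with values in $L^2$. Summing the Sobolev inequality over unit cubes gives:
\[
\|\phi\|_3^3\leqslant C(\cE)\sup_x\|\phi\|^{1/2}_{L^2(B(x,1))}.
\]
Suppose that the proposition fails. Then there are $\epsilon>0$, a sequence $R_k\to\infty$, and for each $k$ at least $\epsilon R_k$ integers $l\in[0,R_k]$ with points $z_l=(l,x_l)$ such that:
\begin{equation}\label{event}
\int_{B(x_l,1)}|\phi(l,x)|^2\,dx\geqslant\epsilon .
\end{equation}
By the Lipschitz bound, the space-time integrals of $|\phi|^2$ and $|\phi|^{10/3}$ over $B(z_l,2)$ are also bounded below. The energy in the region $|x|\geqslant t+\rho$ does not increase, so $|x_l|\leqslant l+C$.

Pass to a subsequence along which the following limits exist vaguely on $\R^4$:
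\[
\bT=\lim_k\ R_k^3\,T(R_kz)\,dz,\qquad\varrho=\lim_k\ R_k^{-1}\sum_l\delta_{z_l/R_k}.
\]
The measure $\bT$ is symmetric and divergence free. The measure $\varrho$ is not zero, and its support $K$ is compact.

We first show that $K$ is small. By \eqref{event}, at every time $t\geqslant l$ the ball $B(x_l,1+t-l)$ contains energy at least $\epsilon/2$. Every $z\in K$ is a limit of points $z_l/R_k$. Therefore:
\[
\bT^{00}\big(\overline{B(z,2r)}\big)\geqslant\epsilon r/2,\qquad z\in K,\quad0<r\leqslant1 .
\]
So $K$ can be covered by $O(1/r)$ balls of radius $5r$, and Theorem \ref{rank} applies to it.

Next we show that $\bT$ dominates $\varrho$ in two ways. Divide \eqref{virial_est} by $R=R_k$ and let $k\to\infty$. Then let $\chi$ decrease to the indicator function of a compact set. With a constant $c>0$ independent of $n$, we obtain the inequality of measures:
\begin{equation}\label{low1}
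\tr\bT+\bT(n,n)\geqslant c\,\varrho .
\end{equation}
In the same way, \eqref{dec} gives for every $\ell=(1,v)$ with $|v|\leqslant1$:
\begin{equation}\label{low2}
\bT(\ell,\partial_t)\geqslant c\,\varrho .
\end{equation}
In particular $\varrho=w|\bT|$ for some bounded $w\geqslant0$. Let $\Theta=d\bT/d|\bT|$. By using countable dense sets of vectors, we see that at $|\bT|$-almost every point the pair $(\Theta,w)$ obeys \eqref{low1} and \eqref{low2} for all $n$ and $\ell$.

Choose such a point in $K$ at which $w>0$ and $\Theta$ has rank one. By symmetry and \eqref{low2}, there $\Theta^{\alpha\beta}=\Theta^{00}\ell^\alpha\ell^\beta$ with $\ell=(1,v)$ and $|v|\leqslant1$. If $|v|=1$ then $\Theta(\ell,\partial_t)=0$, contrary to \eqref{low2}. If $|v|<1$, take $n$ parallel to $\ell$. Then $\tr\Theta+\Theta(n,n)=0$, contrary to \eqref{low1}.
\end{proof}

\section{The Null Form Estimates in General Form}\label{sec_null}

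After duality and conjugation, both quadratic terms in \eqref{beq}--\eqref{ueq} are instances of:
\begin{equation}\label{form}
\cT(b,f,f')=\iint\cR b\cdot(f\nabla f'-f'\nabla f)=-\iint\big(2\cR b\cdot\nabla f+(\dv\cR b)f\big)f' .
\end{equation}
Here $b$ is a vector half-wave and $f,f'$ are scalar half-waves. We denote their signs by $\sigma_b,\sigma_f,\sigma'$ and their frequencies by $N_b,N_f,N'$. By antisymmetry we may assume $N_f\lesssim N'$. Put $N_0=\min(N_b,N_f)$ and $N=\max(N_b,N_f)$. The form vanishes unless $N'\sim N$.

\begin{lem}[Non-resonance]
If $\xi_b+\xi_f+\xi'=0$, then $\Omega=h_b(\xi_b)+h_f(\xi_f)+h'(\xi')$ satisfies:
\begin{equation}\label{res}
|\Omega|\gtrsim N_0^{-1}+N_0\,\angle(\sigma_b\xi_b,\sigma_f\xi_f)^2 .
\end{equation}
\end{lem}

\begin{proof}[Proof of estimate \eqref{res}]
Attach to each factor the future timelike vector $p=\sigma(h(\xi),\xi)$, and write $[p,p']=-g(p,p')$. Squaring the identity $\sigma_bp_b+\sigma_fp_f=(\Omega,0)-\sigma'p'$ gives:
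\[
\mu^2+2\sigma_b\sigma_f[p_b,p_f]=\Omega^2-2\Omega h'(\xi').
\]
Since $[p_b,p_f]\geqslant\mu$, we get $(2-\mu)[p_b,p_f]\lesssim N|\Omega|$. Finally, $[p_b,p_f]\gtrsim N/N_0+NN_0\angle^2$.
\end{proof}

We now make a Whitney decomposition in the angle which appears in \eqref{res}. For dyadic $\theta\in[N_0^{-1},1]$, let $\kappa$ run over nested partitions of the sphere into cells of size comparable to $\theta$, and pick $\omega_\kappa\in\kappa$. For $\theta=1$ there is a single cell. Let $\zeta_\kappa$ be a bump function which equals $1$ within distance $\theta$ of $\kappa$ and vanishes beyond distance $2\theta$. Taking differences of the $\zeta_\kappa$ along nested cells, we obtain:
\[
1=\sum_\theta\sum_\kappa\eta_\kappa(\sigma_b\xi_b/|\xi_b|)\,1_\kappa(\sigma_f\xi_f/|\xi_f|).
\]
Each $\eta_\kappa$ is a bump function on an $O(\theta)$ neighborhood of $\kappa$. Unless $\theta=N_0^{-1}$, it vanishes within distance $\theta$ of $\kappa$. Writing $\nabla^\perp$ for the part of $\nabla$ orthogonal to $\omega_\kappa$, we have from \eqref{form}:
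\begin{equation}\label{whitney}
\cT=-\sum_\theta\theta N_f\sum_\kappa\iint(b_\kappa\cdot f_\kappa)\,f'_\kappa ,
\end{equation}
where:
\begin{align*}
b_\kappa&=\eta_\kappa\big(\cR b,\ \theta^{-1}\omega_\kappa\cdot\cR b,\ \dv\cR b\big),\\
f_\kappa&=(\theta N_f)^{-1}1_\kappa\big(2\nabla^\perp f,\ 2\theta\,\omega_\kappa\cdot\nabla f,\ f\big),
\end{align*}
and $f'_\kappa$ is the restriction of $f'$ to frequencies within $O(\theta N)$ of the line $\R\omega_\kappa$. On the support of $\eta_\kappa$ we have $|\cR\omega_\kappa|\lesssim\theta+N_b^{-1}\lesssim\theta$. So for each $\theta$, these three families of symbols are bounded and have bounded overlap. By \eqref{res}, a term of \eqref{whitney} vanishes if all three factors have modulation less than:
\[
d=cN_0\theta^2 ,
\]
for a small constant $c>0$.

\begin{lem}[General trilinear estimate]\label{tri}
Suppose that two of $b,f,f'$ have $U^2$ norm at most $1$, and that the third has $V^2$ norm at most $1$. Then:
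\begin{equation}\label{tri1}
|\cT|\lesssim N_fN^{\frac12+}.
\end{equation}
Moreover, if $w$ is any one of the three factors:
\begin{equation}\label{tri2}
|\cT|\leqslant C_N\|w\|_{L^4L^4}^{2/5}.
\end{equation}
\end{lem}

\begin{proof}[Proof of estimates \eqref{tri1}--\eqref{tri2}]
Fix $\theta$ in \eqref{whitney}, and decompose the two highest frequency factors further into cubes of side $N_0$. One factor has modulation at least $d$, and we put it in $L^2L^2$. At least one of the remaining two lies in $U^2$, and we put it in $L^2L^\infty$. The last goes in $L^\infty L^2$. We sum over cubes and cells by Cauchy--Schwarz at each fixed time, and then integrate in time. By \eqref{mod} and \eqref{str}, the result is at most a constant times:
\[
\theta N_f\cdot d^{-1/2}\cdot(NN_0)^{1/2}N^{0+}\lesssim N_fN^{\frac12+}.
\]
There are $O(\log2N)$ values of $\theta$, so this proves \eqref{tri1}.

For \eqref{tri2} we make no angular decomposition and take $d=c/N$. The modulation cutoffs are then bounded on $L^4L^4$ with norm $C_N$. If $w$ is not the factor of high modulation, use H\"older's inequality in space-time with exponents $(2,4,4)$, together with \eqref{mod} and \eqref{lowstr}. If it is, use the exponents $(\frac52,\frac{10}3,\frac{10}3)$ and interpolate $L^{5/2}$ between $L^2$ and $L^4$.
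\end{proof}

Estimate \eqref{tri1} loses half a derivative when a low frequency potential acts on a high frequency scalar. In that case we use the equation for the potential, and measure its high modulations in $L^1L^\infty$ as in \cite{KST}.

\begin{lem}[Low frequency potentials]\label{lh}
Let $b$ have frequency $\nu$, and let $f,f'$ have frequencies comparable to $\lambda\gg\nu$ and $V^2$ norms at most $1$. Suppose that $(i\partial_t-h_b)b=G_1+G_2+G_3$, where the $G_i$ have frequency $\nu$ and $G_3$ has modulation $\gtrsim\nu^{-1/2}$. Then:
\begin{multline}\label{lh_est}
|\cT|\lesssim\lambda\,\nu^{0+}\Big(\nu^{-\frac12}\|b\|_{L^2L^\infty}+\nu^{\frac12}\|G_1\|_{L^1L^2}\\
+\|G_2\|_{L^1L^\infty}+\nu^{-\frac14}\|G_3\|_{L^1L^\infty}\Big).
\end{multline}
The terms $G_1$ and $G_2$ may be measures in time.
\end{lem}

\begin{proof}[Proof of estimate \eqref{lh_est}]
Now $N_0=\nu$, and the map $b\mapsto b_\kappa$ has a uniformly integrable kernel. If $f$ or $f'$ has modulation at least $d$, the sum over $\kappa$ in \eqref{whitney} therefore contributes:
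\[
O\big(\theta\lambda\,d^{-1/2}\|b\|_{L^2L^\infty}\big)=O\big(\lambda\nu^{-1/2}\|b\|_{L^2L^\infty}\big).
\]
Otherwise we may replace $b$ by $Q_{\geqslant d}b$. The contribution is then at most a constant times $\theta\lambda\int\sup_\kappa\|Q_{\geqslant d}b_\kappa(t)\|_\infty dt$. With $G=\sum G_i$ we have:
\[
Q_{\geqslant d}b_\kappa(t)=\int k\big(d(t-s)\big)\,e^{-i(t-s)h_b}G_\kappa(s)\,ds ,
\]
for a fixed bounded and rapidly decreasing function $k$. Since $\theta\geqslant\nu^{-1}$, the function $h_b(\xi)-\omega_\kappa\cdot\xi$ is $d$ times a symbol adapted to the sector. So the kernel of $G\mapsto e^{-ith_b}G_\kappa$ has $L^1_x$ norm $O((1+d|t|)^C)$, uniformly in $\kappa$.

It follows that $G_2$ contributes $\lambda\theta d^{-1}\|G_2\|_{L^1L^\infty}$, and $\theta d^{-1}\lesssim1$. For $G_1$, Bernstein's inequality on the sector gives the factor $\theta d^{-1}\cdot\nu^{3/2}\theta\lesssim\nu^{1/2}$. For $G_3$ we may replace $d$ in the last display by a number comparable to $\max(d,\nu^{-1/2})$, and $\theta/\max(d,\nu^{-1/2})\lesssim\nu^{-1/4}$. Summation over $\theta$ costs $\nu^{0+}$.
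\end{proof}

The quadratic current has a decomposition of exactly this kind.

\begin{lem}[Decomposition of the current]\label{current}
Let $f,f'$ be scalar half-waves of frequencies $N_1\leqslant M$, with $U^2$ norms at most $N_1^{-1}$ and $M^{-1}$. Fix a sign $\sigma_b$. Then:
\[
\Lambda_\mu^{-1}P_\nu\cR(f\nabla f'-f'\nabla f)=G_1+G_2+G_3 ,
\]
where $G_3$ has modulation $\gtrsim\nu^{-1/2}$ and:
\begin{equation}\label{cur_est}
\nu^{\frac34}\|G_1\|_{L^1L^2}+\nu^{\frac12}\|G_2\|_{L^1L^\infty}+\|G_3\|_{L^1L^\infty}\lesssim M^{0+}.
\end{equation}
\end{lem}

\begin{proof}[Proof of estimate \eqref{cur_est}]
We may assume $\nu\lesssim M$. Write the left side of the decomposition as:
\[
G(f,f')=\Lambda_\mu^{-1}P_\nu\big(\cR\nabla(ff')-2\cR(f'\nabla f)\big).
\]
Since $\cR\nabla$ has order zero, \eqref{prod} gives $\|G\|_{L^1L^\infty}\lesssim M^{0+}$. Take a dyadic $\theta\sim\nu^{-1/2}$, with $\theta=1$ if $\nu=1$. Let $G_1$ be the part of $G$ in which $f$ or $f'$ has modulation at least $c\theta$. It is bounded by the last line of \eqref{prod}.

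For the remaining part, in which both modulations are less than $c\theta$, put:
\[
G_2=\sum_\kappa\zeta_\kappa\,G(1_\kappa f,f') .
\]
Here the cells have size $\theta$, and the two cutoffs act on the directions of $\sigma_b\xi$ and $\sigma_f\xi_f$. As before, $f'$ may be restricted to within $O(\theta M)$ of $\R\omega_\kappa$. Splitting $\nabla f$ along and across $\omega_\kappa$ gains a factor $\theta$ in the term $\cR(f'\nabla f)$. The proof of the first bound in \eqref{prod}, with Cauchy--Schwarz over cells as well as cubes, now gives $\|G_2\|_{L^1L^\infty}\lesssim(\theta+M^{-1})M^{0+}$.

Let $G_3$ be what is left. It obeys \eqref{cur_est} by the triangle inequality. It involves only angles at least $\theta$, so by \eqref{res} we have $|\Omega|\gtrsim N_0^{-1}+N_0\theta^2\geqslant2\theta$. If $c$ is small, its modulation is therefore $\gtrsim\theta$.
\end{proof}

\section{Iterating the Field Equations I: Reduction to Error Estimates}\label{sec_errI}

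For an interval $I$, let $X=X(I)$ consist of the functions which vanish off $I$, are continuous on $I$ with values in $H^1$, and have finite norm:
\[
\|f\|_X^2=\sum_NN^2\|f_N\|^2_{U^2}.
\]
Let $\Pin=(u^{\mathrm{in}},\bin)$ be a free field multiplied by $1_I$. Duhamel integrals are taken from an endpoint of $I$, which may be $+\infty$, and are multiplied by $1_I$. Equations \eqref{beq}--\eqref{ueq} become:
\begin{equation}\label{int1}
\Psi=\Pin+\cB(u,u)+\cC(\Psi,\Psi,\Psi)+\cS(b,u)+\cV(u,u,u).
\end{equation}
Here $\cB$ comes from $j(u,u)$ in \eqref{beq}, and $\cS$ from the term $a\cdot j(u,\psi)$ in \eqref{ueq}. The operator $\cV(u_1,u_2,u)$ comes from $a_0j_0(u,\psi)$, with $a_0=\Lambda_\mu^{-2}j_0(u_1,u_2)$. Finally, $\cC$ collects the cubic terms $a|\varphi|^2$ and $|a|^2\varphi$, and we write $\cC_b$ for its vector component.

In $\cS$ and $\cV$, let $\nu$ be the frequency of the potential and $\lambda$ that of the last argument. Denote by $\cS^{lo},\cV^{lo}$ the parts where $\nu\leqslant2^{-10}\lambda^{2/3}$, and by $\cS^{hi},\cV^{hi}$ the rest. We substitute the equation for $b$ into $\cS^{lo}$, and define:
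\begin{align*}
\cL_0(\bin;u)&=\cS^{lo}(\bin,u),\\
\cL_1(u_1,u_2;u)&=\cS^{lo}\big(\cB(u_1,u_2),u\big)+\cV^{lo}(u_1,u_2,u),\\
\cL_2(\Psi_1,\Psi_2,\Psi_3;u)&=\cS^{lo}\big(\cC_b(\Psi_1,\Psi_2,\Psi_3),u\big).
\end{align*}
The first argument of $\cL_0$ is always a free field times $1_I$. Since the equation for $b$ is unchanged, \eqref{int1} is equivalent to:
\begin{equation}\label{int2}
\Psi=\Pin+\cB+\cC+\cS^{hi}+\cV^{hi}+\cL_0+\cL_1+\cL_2 .
\end{equation}
We call every argument of these seven operators \emph{active}, except for the last argument of each $\cL_i$.

\begin{prop}[Error estimates]\label{errors}
There is a $c>0$ with the following property, uniformly in $I$. Let $\cM$ be one of the operators in \eqref{int2}, evaluated on dyadic pieces of $X$ norm at most $1$. Let $M$ be the highest frequency of an active argument, and $P$ the highest frequency of any argument. Then:
\begin{align}
\|\cM\|_X&\lesssim M^{-c},\label{e1}\\
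\|\cM\|_X&\leqslant C_M\|f\|_{L^2L^\infty}^c&&\text{for every active argument }f,\label{e2}\\
\|\cM\|_X&\leqslant C_P\|f\|_{L^4L^4}^c&&\text{for every argument }f.\label{e3}
\end{align}
\end{prop}

We prove this in the next section. Here we use it to obtain Theorem \ref{main}. We may take $c<1$. Define three weaker norms:
\[
\|f\|_*=\|\Lambda_1^{-c/2}f\|_X,\quad Z(f)=\sum_NN^{-1}\|f_N\|_{L^2L^\infty},\quad W(f)=\sum_NN^{-1}\|f_N\|_{L^4L^4}.
\]
By \eqref{str}, $Z(f)+W(f)\lesssim\|f\|_*$. The output of $\cL_i$ has frequency comparable to that of its last argument, and the other four operators have output frequency $O(M)$. We can therefore sum the dyadic pieces, using \eqref{e1} for large frequencies and \eqref{e2} or \eqref{e3} for the rest. This gives the following, uniformly in $I$:
\begin{enumerate}
\item[(A)] Each $\cM$ is a bounded multilinear operator on $X$. It remains bounded if the output and the last argument are both measured in $\|\cdot\|_*$.
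\item[(B)] On bounded sets of $X$, $\|\cM\|_X\to0$ if $Z(f)\to0$ for one active argument $f$.
\item[(C)] On bounded sets of $X$, $\|\cM\|_*\to0$ if $W(f)\to0$ for any one argument $f$.
\end{enumerate}

\begin{lem}[Perturbation lemma]\label{pert}
For every $K$ there is an $\eta>0$ such that if $\|\Pin\|_X<K$ and $Z(\Pin)<\eta$, then \eqref{int2} has a solution in $X(I)$ which depends smoothly on $\Pin$. Moreover, uniformly in $I$:
\begin{equation}\label{weak}
\|\Psi-\Pin\|_*\to0\qquad\text{as}\qquad W(\Pin)\to0 .
\end{equation}
Solutions of \eqref{int2} in $X(I)$ are unique, without any smallness assumption.
\end{lem}

\begin{proof}
Let $\Phi(\Psi)$ be the right side of \eqref{int2}, and expand $\Phi(\Psi)-\Phi(\Psi')$ by multilinearity. Apart from the argument $\Psi-\Psi'$, each term has an active argument taken from $\Psi$, $\Psi'$ or $\Pin$. This is the reason for the substitution. By (B), $\Phi$ has Lipschitz constant $\frac12$ on any bounded set where $Z(\Psi)$ and $Z(\Pin)$ are small enough. Such a set contains a fixed ball around $\Pin$ if $\eta$ is small. Again by (B), $\|\Phi(\Pin)-\Pin\|_X\to0$ as $\eta\to0$. So there is a fixed point $\Psi=\Pin+v$, and $\|v\|_X\to0$ as $\eta\to0$. It is smooth in $\Pin$ by the implicit function theorem.

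For uniqueness, note that any two solutions have small $Z$ norm on short intervals and on neighborhoods of $+\infty$. The Lipschitz bound applies there.

To prove \eqref{weak}, insert $\Psi=\Pin+v$ in \eqref{int2}. By (C), the terms containing $\Pin$ tend to zero in $\|\cdot\|_*$. By (A), the other terms are $O(\|v\|_X\|v\|_*)$, and they can be absorbed if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (a).} By Bernstein's inequality, $Z(\Pin)\lesssim|I|^{1/2}\|\Pin\|_X$. Lemma \ref{pert} thus gives a local solution for a time depending only on the $\cH$ norm. The solution map is smooth and commutes with spatial translations, so $H^\infty$ data have smooth solutions. These conserve the energy, and by continuity so do all solutions. The energy controls the $\cH$ norm, so the solutions are global.

\emph{The criterion \eqref{criterion}.} Free fields tend to zero in $L^3$, so the condition is necessary. Assume now that it holds. We show that $\Psi\in X([t_*,\infty))$ for some $t_*$, which implies scattering.

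The first step is the splitting of Morawetz and Strauss \cite{MS}. Choose $t_n\geqslant n$ such that $\int_{t_n-n}^{t_n}\|\varphi\|_3\,dt\to0$. Write the system as $(i\partial_t-h)\Psi=\cN$. For each $N$ we have:
\[
\|P_N\cN(t)\|_1\leqslant C(N,\cE),\qquad\|P_N\cN(t)\|_2\leqslant C(N,\cE)\|\varphi(t)\|_3 .
\]
Both follow from the H\"older and Bernstein inequalities. For the second, use also $a\cdot\nabla\varphi=\dv(a\varphi)-\varphi\dv a$ and $\|a_0\|_{H^1}\lesssim\|\varphi\|_3\|\varpi\|_2$. The free field which agrees with $\Psi$ at time $t_n$ is:
\[
\Psi_n(t)=e^{-ith}\Psi(0)-i\int_0^{t_n}e^{-i(t-s)h}\cN(s)\,ds .
\]
Split the integral at $t_n-n$, and use \eqref{disp} on the earlier part. For $t\geqslant t_n$ we get:
\[
\|P_N\Psi_n(t)\|_\infty\leqslant\|P_Ne^{-ith}\Psi(0)\|_\infty+C(N,\cE)\Big(n^{-1/2}+\int_{t_n-n}^{t_n}\|\varphi\|_3\,ds\Big).
\]
This tends to zero uniformly in $t\geqslant t_n$. Interpolation with \eqref{lowstr} gives:
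\begin{equation}\label{Wsmall}
W\big(1_{[t_n,\infty)}\Psi_n\big)\to0 .
\end{equation}

Choose $K=K(\cE)$ larger than the $X$ norm of any truncated free field which agrees with $\Psi$ at some time, and take $\eta$ from Lemma \ref{pert}. We have:
\[
Z(1_I\Psi_n)^2\lesssim\sum_NN^{-1}\int_I\|P_N\Psi_n\|_\infty^2\,dt .
\]
The right side is additive in $I$ and is $O(K^2)$. So we can divide $[t_n,\infty)$ into consecutive intervals $I_{n,1},\dots,I_{n,L}$, with $L$ independent of $n$, on each of which $Z(1_{I_{n,l}}\Psi_n)\leqslant\eta/2$.

Let $\Psi_{n,l}$ be the free field which agrees with $\Psi$ at the left endpoint of $I_{n,l}$. We claim that $\Psi_{n,l}-\Psi_n\to0$ in $H^{1-c/2}$ as $n\to\infty$. This is trivial for $l=1$. Suppose that it holds for $l$. Then for large $n$, Lemma \ref{pert} applies on $I_{n,l}$, and by uniqueness it shows that $\Psi\in X(I_{n,l})$. By \eqref{Wsmall} and \eqref{weak}, $\|1_{I_{n,l}}(\Psi-\Psi_{n,l})\|_*\to0$. Evaluating at the right endpoint gives the claim for $l+1$. After $L$ steps we conclude that $\Psi\in X([t_n,\infty))$ for large $n$.

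\emph{The rest of part (b).} Given a free field, its $Z$ norm on $[t_*,\infty)$ tends to zero as $t_*\to\infty$. Lemma \ref{pert}, with Duhamel integrals taken from $+\infty$, produces a solution which scatters to it. By (a) this solution is global, and it depends continuously on the free field. Any other solution which scatters to the same free field satisfies \eqref{criterion}. It therefore lies in $X([t_*,\infty))$ and coincides with the first one.

If $\Psi$ scatters, then for large $t_*$ the free field agreeing with $\Psi$ at $t_*$ has small $Z$ norm on $[t_*,\infty)$. This is an open condition on the datum. By Lemma \ref{pert}, the range of $\Omega_+$ is open and $\Omega_+^{-1}$ is continuous. Since $\|\varphi\|_3\to0$, the terms $a\varphi$ and $\Lambda_\mu a_0$ in \eqref{energy} tend to zero in $L^2$. Hence $\cE\circ\Omega_+=\cE_0$. Time reversal gives the statements as $t\to-\infty$.

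\emph{Part (c)} now follows from Proposition \ref{mean} and part (b).
\end{proof}

\section{Iterating the Field Equations II: Proof of the Error Estimates}\label{sec_errII}

We now prove Proposition \ref{errors}. An argument of frequency $N$ has $U^2$ norm at most $N^{-1}$. By duality, we test the right side of \eqref{ueq}, or $\Lambda_\mu$ times that of \eqref{beq}, against a dyadic piece $\psi$ with $\|\psi\|_{V^2}\leqslant1$ and compact support in time. Sums over the frequencies of $\psi$ and of the potential cost at most $M^{0+}$.

In $\cL_1$ and $\cL_2$ the last argument is supported in $I$. We may therefore omit the final cutoff $1_I$ from the inner Duhamel integral. The potential then solves its equation on all of $\R$, and it still obeys \eqref{str}.

\subsection*{The operators $\cB$, $\cC$, $\cS^{hi}$ and $\cV^{hi}$}
Estimate \eqref{tri1} gives:
\begin{equation}\label{Bbound}
\|\cB\|_X\lesssim M^{-\frac12+},\qquad\|\cS(b_\nu,u_\lambda)\|_X\lesssim\nu^{-1}\max(\nu,\lambda)^{\frac12+}.
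\end{equation}
In $\cS^{hi}$ we have $\lambda\lesssim\nu^{3/2}$, so the second bound is $M^{-1/6+}$. For $\cC$, put the highest frequency factor in $L^\infty L^2$ and the others in $L^2L^\infty$. The product is $O(M^{-1+})$ in $L^1L^2$.

Next let $u_1,u_2$ have highest frequency $M'$, and let $a_0=\Lambda_\mu^{-2}P_\nu j_0(u_1,u_2)$. By \eqref{prod}:
\begin{equation}\label{a0}
\|a_0\|_{L^2L^2}\lesssim\nu^{-\frac32}(M')^{-\frac12+},\qquad\|a_0\|_{L^1L^\infty}\lesssim\nu^{-1}(M')^{0+}.
\end{equation}
In $\cV^{hi}$, both $u$ and $\psi$ have frequency $O(\nu^{3/2})$. Hence $\|j_0(u,\psi)\|_{L^2L^2}\lesssim\nu^{3/2+}$ and $M\lesssim(M')^{3/2}$. This proves \eqref{e1} for these four operators.

Estimate \eqref{e3} for $\cB$ and $\cS$ is \eqref{tri2}. For $\cC$ and $\cV$ it follows by putting all four factors in $L^4L^4$. By composition it then holds for the $\cL_i$ as well. For the first four operators, \eqref{e2} follows from \eqref{e3} and $\|f\|^2_{L^4L^4}\leqslant\|f\|_{L^2L^\infty}\|f\|_{L^\infty L^2}$.

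\subsection*{The operators $\cL_0$ and $\cL_2$}
We apply Lemma \ref{lh}. The factor $\lambda$ there is cancelled by the norm of $u$. For $\cL_2$ take $G_1$ to be the whole source, which is $O(\nu^{-1}M^{-1+})$ in $L^1L^2$. This gives \eqref{e1}. It also gives \eqref{e2}, since at the cost of $C_M$ any of the three factors can be put in $L^2L^\infty$.

For $\cL_0$ the source consists of point masses in time at the finite endpoints of $I$. Treating them as $G_1$ gives the bound $\nu^{-1/2+}$, which is \eqref{e1}. For \eqref{e2} with $|I|\geqslant1$, treat them as $G_2$. Their size is at most $C_\nu\|\bin\|_{L^2L^\infty}$, because the free flow at frequency $\nu$ is bounded on $L^\infty$ for unit time. If $|I|<1$, then directly $\|\cL_0\|_X\lesssim\|\bin\|_{L^1L^\infty}\leqslant\|\bin\|_{L^2L^\infty}$.

\subsection*{The operator $\cL_1$}
We must bound:
\begin{equation}\label{Fdef}
\cF=\iint a_0\,j_0(u,\psi)-a\cdot j(u,\psi),
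\end{equation}
where $u,\psi$ have frequencies comparable to $\lambda\gg\nu$, and:
\begin{equation}\label{pots}
\Lambda_\mu^2a_0=P_\nu j_0(u_1,u_2),\qquad(\partial_t^2+\Lambda_\mu^2)a=\cR^2P_\nu j(u_1,u_2).
\end{equation}
Note that $j_0(u,\psi)$ and $j(u,\psi)$ are $O(1)$ in $L^\infty L^1$. Both sources in \eqref{pots} are bounded in $L^1L^\infty$ by $C_M\|u_1\|_{L^2L^\infty}\|u_2\|_{L^2L^\infty}$. So \eqref{e2} follows from Lemma \ref{lh}, with the whole source as $G_2$, and from \eqref{e2} for $\cB$.

By Lemmas \ref{lh} and \ref{current}, together with \eqref{Bbound} and \eqref{a0}:
\begin{equation}\label{F1}
|\cF|\lesssim\nu^{-\frac14}M^{0+}.
\end{equation}
We will show that there is an absolute constant $C_0$ such that:
\begin{equation}\label{F2}
|\cF|\lesssim\nu^{C_0}M^{-\frac1{10}+}\qquad\text{if }M\gg\nu^{20}.
\end{equation}
Take $k=20(C_0+1)$. We use \eqref{F2} when $M\gg\nu^k$, and \eqref{F1} otherwise. In both cases we get a negative power of $M$. This is \eqref{e1}, and so the following proof completes that of Proposition \ref{errors}.

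\begin{proof}[Proof of estimate \eqref{F2}]
Both $u_1$ and $u_2$ now have frequency comparable to $M$. We treat each choice of signs for $u_1,u_2,u,\psi$ separately. Write $\lessapprox$ for bounds which hold up to a factor $\nu^CM^{0+}$, and put $\delta=M^{-1/10}$. By \eqref{prod}, \eqref{Bbound} and \eqref{a0}:
\begin{equation}\label{basic}
\|(a_0,a)\|_{L^2L^\infty}\lessapprox M^{-1/2},\qquad\|P_\nu(j_0,j)(u_1,u_2)\|_{L^1L^\infty}\lessapprox1 .
\end{equation}

\emph{Step 1: frequencies and modulations.} Suppose that $\lambda\leqslant M^{1/4}$. Then \eqref{Bbound}, the first bound in \eqref{a0}, and $\|j_0(u,\psi)\|_{L^2L^2}\lesssim\lambda^{1+}$ give $|\cF|\lessapprox\lambda M^{-1/2}\leqslant M^{-1/4}$. So we may assume $\lambda>M^{1/4}$.

If $u$ or $\psi$ has modulation at least $\delta$, their currents are $O(\delta^{-1/2})$ in $L^2L^1$. By \eqref{basic} this contributes $\lessapprox(\delta M)^{-1/2}$. We may therefore replace $u$ and $\psi$ by $Q_{<\delta}u$ and $Q_{<\delta}\psi$.

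\emph{Step 2: opposite signs.} Suppose that $u$ and $\psi$ have opposite signs. Then $j(u,\psi)$ has time frequency comparable to $\lambda$. In that region the inverse of $\partial_t^2+\Lambda_\mu^2$ has a kernel of $L^1$ norm $\lessapprox\lambda^{-2}$. The symbol of $j_0(u,\psi)$ is half the difference of two values of $\Lambda_1$, at points $O(\nu)$ apart. After a decomposition into cubes of side $\nu$, the relevant part of $j_0(u,\psi)$ is thus $O(\nu/\lambda)$ in $L^\infty L^1$. By \eqref{basic}, $|\cF|\lessapprox\lambda^{-1}$.

So let $u$ and $\psi$ have the same sign $\sigma$. Their currents have Fourier support where $|\tau|\leqslant|\xi|+2\delta$. As $|\xi|\lesssim\nu$ and $\nu\delta\ll1$, this implies $\tau^2-|\xi|^2\leqslant\mu^2/4$. Let $\beta(\tau,\xi)$ be the symbol of $P_\nu$ times a smooth function of $\tau^2-|\xi|^2$ which equals $1$ below $\mu^2/4$ and $0$ above $\mu^2/2$. In \eqref{Fdef} we may then take:
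\[
a_0=\frac{\beta}{\Lambda_\mu^2}\,j_0(u_1,u_2),\qquad a=\frac{\beta\,\cR^2}{\Lambda_\mu^2-\tau^2}\,j(u_1,u_2).
\]
Call a space-time multiplier \emph{harmless} if its kernel is $O(\nu^C(1+|t|+|x|)^{-5})$. These two multipliers are harmless, because $\Lambda_\mu^2-\tau^2\geqslant\mu^2/2$ on the support of $\beta$.

On that support $|\tau|\lesssim\nu$. So if $u_1$ and $u_2$ have opposite signs, one of them must have modulation $\gtrsim M$. The last line of \eqref{prod} and Bernstein's inequality then give $|\cF|\lessapprox M^{-1/2}$. We may thus assume that they have the same sign $\sigma_1$.

\emph{Step 3: decomposition into beams.} Decompose $u_1$ into cubes $q$ of side $\nu$ with centers $\xi_q$. Let $u_{2,q}$ be the restriction of $u_2$ to a fixed dilate of $q$. Decompose $u$ and $\psi$ in the same way, using cubes $q'$. Define:
\begin{align*}
n_q&=|\xi_q|\,u_{1,q}\overline{u_{2,q}},& v_q&=\sigma_1\xi_q/|\xi_q|,\\
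n'_{q'}&=|\xi_{q'}|\,u_{q'}\overline{\psi_{q'}},& v'_{q'}&=\sigma\xi_{q'}/|\xi_{q'}| .
\end{align*}
By \eqref{str} and orthogonality:
\begin{equation}\label{beams}
\sum_q\|n_q\|_{L^1L^\infty}\lessapprox1,\qquad\sup_t\sum_{q'}\|n'_{q'}(t)\|_{L^1}\lesssim1 .
\end{equation}
On each cube we replace $\xi$ by $\xi_q$ and $\Lambda_1$ by $|\xi_q|$. This changes the symbols by $O(\nu)$, so by the same estimates the error in $\cF$ is $\lessapprox M^{-1}+\lambda^{-1}$. The two currents become $\sigma_1\sum(1,-v_q)n_q$ and $\sigma\sum(1,-v'_{q'})n'_{q'}$. It remains to bound:
\begin{equation}\label{sum}
\sum_{q,q'}\iint\big(\Gamma_{v_q,v'_{q'}}n_q\big)\,n'_{q'},\qquad
\Gamma_{v,v'}=\beta\Big(\frac1{\Lambda_\mu^2}-\frac{v\cdot\cR^2v'}{\Lambda_\mu^2-\tau^2}\Big).
\end{equation}
The multipliers $\Gamma_{v,v'}$ are uniformly harmless.

\emph{Step 4: transverse beams.} Consider the pairs with $|v_q-v'_{q'}|\geqslant\delta$. The group velocities on the two cubes differ from $v_q$ and $v'_{q'}$ by $O(\nu M^{-1/4})\ll\delta$, so \eqref{bil} applies. Uniformly under space-time translations of $u_1$ and $u_2$, and summing over these pairs, we have:
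\[
\sum\|u_{1,q}u_{q'}\|^2_{L^2L^2}\lessapprox\delta^{-1}(M\lambda)^{-2},\qquad
\sum\|u_{2,q}\psi_{q'}\|^2_{L^2L^2}\lessapprox M^{-1}.
\]
The second bound uses only \eqref{str} and $\psi\in L^\infty L^2$. By Cauchy--Schwarz, these pairs contribute $\lessapprox(\delta M)^{-1/2}$ to \eqref{sum}.

\emph{Step 5: parallel beams.} If $|v-v'|<\delta$, then $\Gamma_{v,v'}-\Gamma_{v',v'}$ is $\delta$ times a harmless multiplier. By \eqref{beams}, this difference contributes $\lessapprox\delta$. Since $v'\cdot\cR^2v'=1-(v'\cdot\xi)^2/\Lambda_\mu^2$, the electric and magnetic terms combine to give:
\[
\Gamma_{v',v'}=\beta\,\frac{(v'\cdot\xi)^2-\tau^2}{\Lambda_\mu^2\,(\Lambda_\mu^2-\tau^2)} .
\]
This is a harmless multiplier times $\partial_t+v'\cdot\nabla$. We move that derivative onto $n'_{q'}$ by integration by parts. On the dilate of $q'$ we have $|v'_{q'}\cdot\xi-\sigma\Lambda_1(\xi)|\lesssim\nu^2/\lambda$, and $u,\psi$ have modulation at most $\delta$. Therefore:
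\[
\sup_t\sum_{q'}\|(\partial_t+v'_{q'}\cdot\nabla)n'_{q'}(t)\|_{L^1}\lesssim\delta+\nu^2/\lambda .
\]
With the first bound in \eqref{beams}, these pairs contribute $\lessapprox\delta$. Adding all the contributions gives $|\cF|\lessapprox\delta=M^{-1/10}$, which is \eqref{F2}.
\end{proof}

\section{Appendix}

For completeness we recall the proofs of the standard linear estimates.

\begin{proof}[Proof of Lemma \ref{linear}]
By stationary phase, the kernel of $P_Ne^{-ith}$ is $O(N^{5/2}|t|^{-3/2})$; see \cite{Br,GV}. It is also $O(N^3)$, and this gives \eqref{disp}.

Let $K(t,x)$ be the same kernel with an additional smooth cutoff to a cube of side $\nu$. If $N\gg1$, we may assume after a bounded subdivision and a rotation that the cube lies near the $\xi_3$ axis. For fixed $\xi_3$, the Hessian of $h$ in $(\xi_1,\xi_2)$ is definite and of size $N^{-1}$. Stationary phase in these two variables gives the middle bound in:
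\[
|K(t,x)|\lesssim\min\big(\nu^3,\ N\nu|t|^{-1},\ N^{5/2}|t|^{-3/2}\big).
\]
For $N\sim1$ the middle bound follows from the other two. Splitting the time integral at $N\nu^{-2}$ and $N^3\nu^{-2}$, we find $\|K\|_{L^1L^\infty}\lesssim N\nu\log2N$. The $TT^*$ argument now gives \eqref{str} for a free wave and a single cube. Orthogonality gives it for a free wave and the whole family $m_k$. Summing squares over the intervals $I_k$ gives it for atoms, and the triangle inequality extends it to $U^2$. The bound for $\sum\|m_kf\|_{U^2}^2$ is checked on atoms in the same way.

For \eqref{bil}, first take free waves. The space-time Fourier transform of their product at $(\tau,\xi)$ is an integral against the measure $\delta_0(\tau+h(\eta)+h'(\xi-\eta))\,d\eta$. Integrating first in the direction $e$ shows that this measure has mass $O(\nu^2/\delta)$ on the relevant set. Cauchy--Schwarz and Plancherel's theorem give \eqref{bil} for free waves, and hence for $U^2$.
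\end{proof}

\end{document}
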